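\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{algorithm,algpseudocode}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{definition}{Definition}
\newtheorem{oracle}{Oracle}

\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\ot}{\tilde{O}}
\newcommand{\cP}{\mathcal{P}}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\sym}{sym}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\nnz}{nnz}

\title{Perron--Frobenius Theory from Polylogarithmically Many\\ Matrix--Vector Products:\\
\normalsize Implicit M-Matrices, Undirected Preconditioners for Directed Graphs, and Nonlinear Eigenvectors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that computing the Perron vector of a non-negative $n\times n$ matrix, and solving a linear system in an asymmetric M-matrix, are no harder than multiplying the matrix and its transpose by a vector, up to polylogarithmic factors. Our algorithms never read an entry of the matrix. They make a number of black-box products that is polylogarithmic in the dimension, the condition number and the accuracy, and they spend nearly linear time in $n$ on everything else. The products need only inverse-polynomial accuracy.

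Earlier algorithms with polylogarithmic dependence on the condition number read all nonzero entries, or were restricted to symmetric matrices and took quadratic time. For matrices with arbitrary signs, $\Omega(n)$ products are known to be necessary.

The proof has two parts. First, every row-column diagonally dominant M-matrix has a \emph{symmetric} diagonally dominant preconditioner of polylogarithmic quality, namely a sum of symmetrized resolvents. Second, a symmetric diagonally dominant M-matrix can be learned from products, in nearly linear time, by hashing its random walks. Together these reduce directed Laplacian solving to undirected Laplacian solving without sparsifying any directed graph. The eigenvector algorithm extends to a broad class of order-preserving nonlinear maps.
\end{abstract}

\section{Introduction}

By the Perron--Frobenius theorem, an irreducible non-negative matrix $A\in\R^{n\times n}$ has a positive eigenvector whose eigenvalue is the spectral radius $\rho(A)$. Finding this vector, and solving linear systems in the associated M-matrices $sI-A$, are basic tasks in the study of Markov chains, networks and input-output economies.

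There are two families of fast algorithms for these tasks. The power method and its Krylov relatives use $A$ only through matrix--vector products. They therefore apply to matrices that are too large to write down but quick to multiply by, such as convolutions, kernel matrices and Jacobians of programs. However, the number of products they need is polynomial in the condition number. The second family comes from Laplacian solvers. Ahmadinejad, Jambulapati, Saberi and Sidford~\cite{AJSS} showed that both tasks can be solved in time nearly linear in $\nnz(A)$ and polylogarithmic in the condition number. The solvers behind their result work on the graph of $A$ edge by edge, so a dense matrix costs $\Omega(n^2)$ time however quickly it can be applied.

In this paper we obtain the advantages of both families at once. A \emph{product} means one evaluation of $Ax$ or $A^\top x$, to inverse-polynomial accuracy, for a vector $x$ of our choice.

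\begin{theorem}[Perron Vectors from Products]\label{thm:perron}
Let $A\in\R^{n\times n}_{\ge0}$ be irreducible, let $K\ge2$ bound the ratio between the largest and smallest entries of its right Perron vector, and let $\epsilon\in(0,1)$. There is an algorithm that with high probability computes $s>0$ and $r\in\R^n_{>0}$ with
\[
e^{-\epsilon}s\,r\le Ar\le e^{\epsilon}s\,r \quad\text{entrywise},\qquad\text{and hence}\qquad e^{-\epsilon}s\le\rho(A)\le e^{\epsilon}s .
\]
It uses $\log^{O(1)}(nK/\epsilon)$ products and $n\log^{O(1)}(nK/\epsilon)$ additional time.
\end{theorem}

As in~\cite{AJSS}, the eigenvector algorithm rests on a solver for M-matrices.

\begin{theorem}[M-Matrix Systems from Products]\label{thm:msolve}
Let $A\in\R^{n\times n}_{\ge0}$, $s>\rho(A)$ and $M=sI-A$. Let $K\ge\max\{2,\,s\|M^{-1}\|_\infty,\,s\|M^{-1}\|_1\}$. There is an algorithm that, given $s$, $K$, $b\in\R^n$ and $\epsilon\in(0,1)$, with high probability computes $x$ with $\|b-Mx\|_2\le\epsilon\|b\|_2$. It uses $\log^{O(1)}(nK/\epsilon)$ products and $n\log^{O(1)}(nK/\epsilon)$ additional time.
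\end{theorem}

The parameter $K$ in Theorem~\ref{thm:msolve} is the one used in~\cite{AJSS}. Thus $\nnz(A)$ in their running time can be replaced by the cost of any algorithm for multiplying by $A$ and $A^\top$. Non-negativity is essential. For general symmetric matrices, finding the top eigenvalue or solving a linear system to inverse-polynomial accuracy takes $\Omega(n)$ products, even with randomization and unlimited computation~\cite{BHSW}.

The proof also gives something new for explicit sparse matrices. The only nontrivial subroutine we call is a solver for symmetric diagonally dominant (SDD) systems. So a directed Laplacian system reduces to polylogarithmically many undirected ones, each with nearly linearly many edges in $n$.

\subsection{M-Matrices, Resolvents, and Undirected Graphs}\label{sec:motivation}

The directed cycle shows both the difficulty and the way around it. Let $A$ be the cyclic shift and let $M=(1+1/n)I-A$. A vector obtained from $e_1$ by $k$ products and linear combinations has at most $2k+1$ nonzero entries, while $M^{-1}e_1$ is spread over the whole cycle. Krylov methods therefore need $\Omega(n)$ steps. Preconditioning by the symmetric part of $M$ does not help. At frequency $\theta\in[1/n,1]$ the eigenvalue of $M$ has modulus about $\theta$, but its real part is only about $\theta^2+1/n$.

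Now run the walk for a geometric number of steps with mean about $1/\beta$. The generator of this longer walk is a multiple of
\[
Y_\beta=\beta M(M+\beta I)^{-1}.
\]
Its symmetric part is an undirected graph whose edges have length about $1/\beta$, and at frequency $\theta\approx\beta$ that graph has eigenvalue about $\theta$. So the sum of these graphs over dyadic $\beta$ has the right size at every frequency, up to logarithmic factors. We prove that the same holds for every row-column diagonally dominant (RCDD) M-matrix, normal or not.

\subsection{Previous Work}

\paragraph{Explicit matrices.}
Spielman and Teng~\cite{ST14} solved SDD systems in nearly linear time. Cohen et al.\ reduced directed Laplacians to Eulerian ones~\cite{C16} and solved the latter in almost linear~\cite{C17} and then nearly linear time~\cite{C18}. The paper~\cite{AJSS} extended the reduction to all M-matrices, and we use its scaling procedure in Section~\ref{sec:scaling}. The solvers of~\cite{C17,C18} rely on sparsifying Eulerian graphs while keeping degrees exactly balanced, a primitive that has since been studied in depth~\cite{KMP,JSSTZ,PSZZ}. Other recent work on explicit matrices treats entrywise accuracy~\cite{FGY}, parallel M-matrix scaling~\cite{LST}, and $p\to q$ norms of non-negative matrices~\cite{PS}.

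\paragraph{Implicit matrices.}
The closest earlier result is due to Jambulapati, Shiragur and Sidford~\cite{JSS}, and was developed further in~\cite{JLMSST}. They recover a spectral approximation of a \emph{symmetric} Laplacian or M-matrix from polylogarithmically many products with the matrix or its inverse. Their method solves a semidefinite program with a variable for each pair of vertices and takes $\ot(n^2)$ time. It gives a better approximation factor than we need. Our contributions relative to it are the treatment of asymmetric matrices and the $\ot(n)$ running time. For asymmetric M-matrices we know of no earlier polylogarithmic bound on the number of products, whatever the additional time. The relation between multiplying and solving for kernel graphs is studied in~\cite{ACSS}.

\paragraph{Ideas that we borrow.}
Our symmetrization lemma is a finite-dimensional endpoint version of Kato's comparison between the fractional powers of an accretive operator and of its adjoint~\cite{Kato}. We prove it with square functions in the style of McIntosh~\cite{McI}. A sum of symmetrized Schur complements plays a related role in~\cite{C18}, as the norm in which a sparse LU factorization is analyzed. Our learning algorithm uses Cauchy sketches~\cite{Indyk}, the hash functions of~\cite{DIIM}, and the entropy method for comparing walks from adjacent vertices (see~\cite{BDKY}). It recurses on cut edges as in~\cite{ST11} and outputs a Steiner preconditioner~\cite{Gremban}. Grouping vertices by smoothed random vectors is a familiar heuristic in algebraic multigrid~\cite{LB}.

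\subsection{Overview of Approach}

After diagonal scaling, $M$ is RCDD. We show that $M+\alpha I$ is preconditioned by $\alpha I$ plus the symmetric parts of the matrices $Y_\beta$ with $\beta=2\alpha,4\alpha,\dots,1$. These involve only shifts larger than $\alpha$. We can therefore lower $\alpha$ one halving at a time, provided we can turn a routine for multiplying by a symmetric Laplacian into a small explicit approximation of it.

To do so we cluster the vertices so that random walks from any two vertices of a cluster overlap. A weighted star on each such cluster is spectrally bounded by the unknown Laplacian, up to a polylogarithmic factor. An entropy estimate shows that most of the edge weight falls inside clusters, and we repeat on the rest. Each round requires solving a linear system in the unknown matrix, and the stars from earlier rounds precondition exactly that system.

Every stage produces an explicit preconditioner. The next stage uses this preconditioner and does not call the routine that built it, so the costs of the stages add.

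\subsection{Overview of Results}

Theorems~\ref{thm:perron} and~\ref{thm:msolve} come from the next theorem. A \emph{$\delta$-dominant} matrix is an M-matrix of norm at most one whose row and column sums are at least $\delta$. A \emph{star form} is a symmetric matrix given by an undirected graph made of stars. Both are defined in Section~\ref{sec:prelim}.

\begin{theorem}[Undirected Preconditioners for Directed Graphs]\label{thm:precon}
Let $S\in\R^{n\times n}$ be $\delta$-dominant and let $N\ge n/\delta$. Using $\log^{O(1)}N$ products with $S$ and $S^\top$ and $n\log^{O(1)}N$ additional time, one can with high probability compute a star form $G$ of size $O(n\log^2N)$ such that all singular values of $G^{-1/2}SG^{-1/2}$ lie between $\Omega(\log^{-7}N)$ and $4$.
\end{theorem}

We prove Theorem~\ref{thm:perron} in a nonlinear form, Theorem~\ref{thm:nonlinear}, which covers all compositions of weighted power means with bounded exponents. Section~\ref{sec:apps} gives the following applications.
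\begin{itemize}
\item \textbf{Markov chains.} The stationary distribution can be found with a number of products, or of passes over a stream, that is polylogarithmic in $n$ and the mixing time.
\item \textbf{Dense structured matrices.} M-matrix systems built from convolutions and diagonal scalings can be solved in $\ot(n)$ time. Random walk kernels of labeled graphs can be computed in matrix multiplication time when the number of labels is constant.
\item \textbf{Inverse M-matrices.} The converse of Theorem~\ref{thm:msolve} holds, so multiplying and solving are equivalent up to polylogarithmic factors.
\item \textbf{Tensors and matrix scaling.} We obtain high-accuracy algorithms for Perron vectors of non-negative tensors and for scaling an implicitly given matrix.
\end{itemize}
The powers of the logarithm are large and we have not optimized them. As in~\cite{AJSS}, the bounds depend on $\log K$, which can be polynomial in $n$ for badly conditioned inputs.

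\subsection{Paper Organization}

Section~\ref{sec:prelim} fixes the notation and the model. Section~\ref{sec:overview} proves the three inequalities on which the algorithms rest. Section~\ref{sec:solve} gives the algorithms, with inexact products, and proves Theorems~\ref{thm:precon} and~\ref{thm:msolve}. Section~\ref{sec:perron} treats eigenvectors and Section~\ref{sec:apps} the applications. Appendix~\ref{app} proves the routine lemmas of Section~\ref{sec:prelim}.

\section{Preliminaries}\label{sec:prelim}

\subsection{Notation}

\textbf{Vectors and matrices.} We assume $n\ge2$. Inequalities, exponentials, logarithms, products and quotients of vectors are entrywise, and $\log$ is the natural logarithm. We write $\one$ for the all-ones vector and $\osc(x)=\max_ix_i-\min_ix_i$. For a matrix $B$, we let $B_i$ be its $i$th row, $\sym B=(B+B^\top)/2$, and $\|B\|_p$ its induced $\ell_p$ norm. The symbol $\preceq$ is the semidefinite order, and $\|x\|_G=(x^\top Gx)^{1/2}$.

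\medskip\noindent
\textbf{Costs.} We count real arithmetic operations and comparisons, and allow uniform and Cauchy random numbers. Each result has a size parameter $N\ge n$, which is $nK/\epsilon$ in Theorems~\ref{thm:perron} and~\ref{thm:msolve}. The notation $\ot$ hides powers of $\log N$. \emph{High probability} means $1-N^{-c}$ for any desired constant $c$.

\medskip\noindent
\textbf{Accuracy.} A routine \emph{applies} $B$ to accuracy $\eta$ if on input $x$ it returns $y$ with $\|y-Bx\|_2\le\eta\|x\|_2$. The error may be adversarial. When no accuracy is stated, we mean $N^{-c}$ for any constant $c$ that the caller requests.

\begin{oracle}[Products]
The input matrix $A$ is given by routines that apply $A$ and $A^\top$ to accuracy $\eta\|A\|_2$, for a requested $\eta\ge N^{-O(1)}$. Each call is one product.
\end{oracle}

In particular, queries and answers may be rounded to $O(\log N)$ bits per entry. Our routines are nested only to constant depth, so all required accuracies remain inverse polynomial.

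\subsection{M-Matrices and the Perron--Frobenius Theorem}

We use the following standard facts~\cite{BP}. If $A\ge0$ and $s>\rho(A)$, then $sI-A$ is called a nonsingular M-matrix, and $(sI-A)^{-1}=\sum_{k\ge0}s^{-k-1}A^k\ge0$. A matrix with non-positive off-diagonal entries and positive row sums is a nonsingular M-matrix. An irreducible $A\ge0$ has a positive eigenvector with eigenvalue $\rho(A)$. If $r>0$ and $ar\le Ar\le br$, then $a\le\rho(A)\le b$.

\subsection{Diagonally Dominant Matrices}

\begin{definition}[Dominant Matrix]
For $\delta\in(0,1]$, a matrix $S$ is \emph{$\delta$-dominant} if its off-diagonal entries are non-positive, $\|S\|_2\le1$, $S\one\ge\delta\one$ and $S^\top\one\ge\delta\one$.
\end{definition}

If $S$ is $\delta$-dominant then so is $\sym S$. Hence $\sym S\succeq\delta I$ and $\|S^{-1}\|_2\le1/\delta$. A \emph{Laplacian} is a symmetric matrix $L$ with $x^\top Lx=\sum_{\{i,j\}}w_{ij}(x_i-x_j)^2$ for weights $w_{ij}\ge0$. Its \emph{edges} are the pairs with $w_{ij}>0$.

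\begin{definition}[Star Form]
For a partition $\cP$ of $[n]$ and $\mu\in\R^n_{>0}$, let $V(\cP,\mu)$ be the symmetric matrix with
\[
x^\top V(\cP,\mu)x=\sum_{C\in\cP}\ \min_{z\in\R}\ \sum_{i\in C}\mu_i(x_i-z)^2 .
\]
A \emph{star form} is a positive diagonal matrix plus a sum of $q$ such matrices, stored as the list of partitions and weights. Its \emph{size} is $(q+1)n$.
\end{definition}

Star forms are closed under sums and positive multiples. We invert them with the one algorithm that we take from the literature.

\begin{theorem}[SDD Solver~\cite{ST14}]\label{thm:sdd}
Let $H$ be a positive definite SDD matrix with $m$ nonzero entries. Given $b$ and $\eta,p\in(0,1/2)$, one can with probability $1-p$ compute $x$ with $\|x-H^{-1}b\|_H\le\eta\|H^{-1}b\|_H$ in time $m\log^{O(1)}(m/(\eta p))$.
\end{theorem}

The next three lemmas are proved in Appendix~\ref{app}. Call a positive definite matrix \emph{moderate} if its eigenvalues lie between $N^{-O(1)}$ and $N^{O(1)}$. All star forms that we construct are moderate.

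\begin{lemma}\label{lem:star}
If $G$ is a moderate star form of size $\ot(n)$, then $G$ and $G^{-1}$ can be applied in $\ot(n)$ time, with high probability.
\end{lemma}

\begin{lemma}[Preconditioned Iteration]\label{lem:iter}
Let $G$ be moderate. Suppose the singular values of $G^{-1/2}BG^{-1/2}$ lie in a known interval $[a,b]$ with $1/a,\,b\le\log^{O(1)}N$. Then $B^{-1}$ and $B^{-\top}$ can be applied using $\ot(1)$ applications of $B$, $B^\top$ and $G^{-1}$, and $\ot(n)$ additional time.
\end{lemma}

\begin{lemma}[Resolvents]\label{lem:resolvent}
Let $\sym M\succeq0$ and $\beta>0$. Put $Q=\beta(M+\beta I)^{-1}$ and $Y=MQ=\beta(I-Q)$.
\begin{enumerate}
\item[(a)] $\|Q\|_2\le1$ and $\|Y\|_2\le\beta$. For all $x$, both $\|Yx\|_2^2$ and $\|Y^\top x\|_2^2$ are at most $\beta\,x^\top Yx$.
\item[(b)] If $M$ is $\delta$-dominant, then $Y$ is $\frac{\delta\beta}{1+\beta}$-dominant.
\end{enumerate}
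\end{lemma}

\section{A Technical Overview of Approach}\label{sec:overview}

This section contains the mathematical core of the paper. Its statements concern exact matrices and are proved in full. Numerical error enters only in Section~\ref{sec:solve}.

\subsection{From RCDD Matrices to Symmetric Matrices}

Fix a matrix $M$ with $\sym M\succeq0$ and $\|M\|_2\le1$. For $j\ge0$ define
\begin{equation}\label{eq:scales}
\beta_j=2^{-j},\qquad Q_j=\beta_j(M+\beta_jI)^{-1},\qquad Y_j=MQ_j,\qquad F_j=\beta_jI+\sum_{i<j}\sym Y_i .
\end{equation}
By Lemma~\ref{lem:resolvent}, $F_j$ is positive definite, and it is SDD when $M$ is dominant.

\begin{lemma}[Symmetrization]\label{lem:sym}
For every $J\ge1$, the singular values of $F_J^{-1/2}(M+\beta_JI)F_J^{-1/2}$ lie in $[1/(6J^2),\,4]$.
\end{lemma}

\begin{proof}
Write $\alpha=\beta_J$ and $F=F_J$. Define two norms by
\[
g(y)^2=\alpha\|y\|_2^2+\sum_{j<J}\frac{\|Y_jy\|_2^2}{\beta_j},\qquad
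g_*(x)^2=\alpha\|x\|_2^2+\sum_{j<J}\frac{\|Y_j^\top x\|_2^2}{\beta_j}.
\]
By Lemma~\ref{lem:resolvent}(a), both are at most $\|\cdot\|_F$.

\emph{Upper bound.} Fix $x$ and $y$. For $j<J$ let $a_j=\|Y_j^\top x\|_2/\sqrt{\beta_j}$ and $b_j=\|Y_jy\|_2/\sqrt{\beta_j}$. Let $a_J=\sqrt\alpha\|x\|_2$ and $b_J=\sqrt\alpha\|y\|_2$. Then $\|a\|_2=g_*(x)$ and $\|b\|_2=g(y)$. The identities
\[
Y_{j-1}-Y_j=Y_{j-1}Y_j/\beta_{j-1},\qquad M-Y_0=Y_0(I+M)Y_0
\]
hold for a scalar $M$, and so for matrices, since both sides are rational functions of $M$. The first gives $|x^\top(Y_{j-1}-Y_j)y|\le a_{j-1}b_j$ for $1\le j<J$. Also $|x^\top Y_{J-1}y|\le\|Y_{J-1}^\top x\|_2\|y\|_2=\sqrt2\,a_{J-1}b_J$. Telescoping and Cauchy--Schwarz yield
\begin{equation}\label{eq:Ybound}
|x^\top Y_jy|\le\sqrt2\,g_*(x)g(y)\qquad\text{for all }j<J .
\end{equation}
The second identity gives $|x^\top(M-Y_0+\alpha I)y|\le2a_0b_0+a_Jb_J\le2g_*(x)g(y)$. Hence $|x^\top(M+\alpha I)y|\le4\|x\|_F\|y\|_F$, which is the upper bound.

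\emph{Lower bound.} Summing~\eqref{eq:Ybound} with $y=x$ gives $\|x\|_F^2\le(1+\sqrt2J)g_*(x)g(x)$. Since $g(x)\le\|x\|_F$,
\begin{equation}\label{eq:Fg}
\|x\|_F\le3J\,g_*(x)\qquad\text{for all }x .
\end{equation}
Now let
\[
Z=\Big(\alpha I+\sum_{j<J}Y_j\Big)(M+\alpha I)^{-1}=Q_J+\sum_{j<J}Q_j(I-Q_J).
\]
By Lemma~\ref{lem:resolvent}(a), $\|Z\|_2\le J+1\le2J$. The matrix $Z^\top$ commutes with every $Y_j^\top$, so $g_*(Z^\top x)\le2J\,g_*(x)$. With~\eqref{eq:Fg} this gives $\|Z^\top x\|_F\le6J^2\|x\|_F$. Therefore
\[
\|x\|_F^2=(Z^\top x)^\top(M+\alpha I)x\le6J^2\,\|x\|_F\,\|(M+\alpha I)x\|_{F^{-1}},
\]
which is the lower bound.
\end{proof}

Replacing $F_J$ by any $G$ with $F_J\preceq G\preceq\kappa F_J$ lowers the singular values by a factor of at most $\kappa$, and does not raise them. So a crude approximation of each undirected graph $\sym Y_j$ is enough, and no degrees have to be preserved.

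\subsection{From Random Walks to Stars}

Let $L$ be a Laplacian with weights $w$. Fix $\mu\in\R^n_{>0}$ and $t>0$, and put
\[
D=\diag(\mu),\qquad W=(D+tL)^{-1}D .
\]
The matrix $W$ is non-negative, $W\one=\one$, and $DW$ is symmetric. Its row $W_i$ is the law of a random walk from $i$ stopped at an exponential time. Let $d_{ij}=\|W_i-W_j\|_1$.

\begin{lemma}[Overlapping Walks Support a Star]\label{lem:overlap}
If $d_{ij}\le1$ whenever $i$ and $j$ lie in the same part of $\cP$, then $V(\cP,\mu)\preceq8tL$.
\end{lemma}

\begin{proof}
Fix $x$ and let $f_i=\sum_kW_{ik}(x_i-x_k)^2$. Applying $I-(I+X)^{-1}\preceq X$ to $X=tD^{-1/2}LD^{-1/2}$ gives $D-DW\preceq tL$. Hence
\[
\sum_i\mu_if_i=2x^\top(D-DW)x\le2t\,x^\top Lx .
\]
If $d_{ij}\le1$ then $\sum_k\min\{W_{ik},W_{jk}\}\ge1/2$. Multiply the inequality $(x_i-x_j)^2\le2(x_i-x_k)^2+2(x_j-x_k)^2$ by $\min\{W_{ik},W_{jk}\}$ and sum over $k$. This gives $(x_i-x_j)^2\le4(f_i+f_j)$. So for each part $C$,
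\[
\min_z\sum_{i\in C}\mu_i(x_i-z)^2=\frac{\sum_{i,j\in C}\mu_i\mu_j(x_i-x_j)^2}{2\sum_{i\in C}\mu_i}\le4\sum_{i\in C}\mu_if_i .
\]
Summing over the parts proves the claim.
\end{proof}

\begin{lemma}[Adjacent Walks Overlap]\label{lem:entropy}
$\displaystyle\sum_{\{i,j\}}w_{ij}d_{ij}^2\le\frac{\log n}{t}\sum_i\mu_i$.
\end{lemma}

\begin{proof}
We may treat each connected component separately, so assume that all entries of $W$ are positive. The column $q=We_k$ satisfies $tLq=\mu_ke_k-Dq$. Taking the inner product with $\log q$ gives
\[
t\sum_{\{i,j\}}w_{ij}(W_{ik}-W_{jk})\log\frac{W_{ik}}{W_{jk}}=\mu_k\log W_{kk}-\sum_i\mu_iW_{ik}\log W_{ik}.
\]
Sum over $k$. Since $W_{kk}\le1$ and each row has entropy at most $\log n$, the right side is at most $(\log n)\sum_i\mu_i$. On the left, the coefficient of $tw_{ij}$ is $\mathrm{KL}(W_i\|W_j)+\mathrm{KL}(W_j\|W_i)$. By Pinsker's inequality this is at least $d_{ij}^2$.
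\end{proof}

The right side in Lemma~\ref{lem:entropy} depends only on $\mu$, and not on the total weight of $L$. This lets us shrink $\mu$ from round to round while always walking on the original graph, which is the only graph we can multiply by.

\section{Solving M-Matrix Systems from Inexact Products}\label{sec:solve}

\subsection{Learning a Symmetric Matrix}

\begin{theorem}\label{thm:learn}
Let $U$ be symmetric and $\delta$-dominant, and let $N\ge n/\delta$. With high probability, Algorithm~\ref{alg:learn} uses $\ot(1)$ applications of $U$ and $\ot(n)$ additional time, and returns a star form $H$ of size $O(n\log N)$ with
\[
U\preceq H\preceq O(\log^5N)\,U .
\]
\end{theorem}

Write $U=L+\diag(u)$ with $u=U\one\ge\delta\one$. Then $L$ is a Laplacian, with weights $w$ and weighted degrees at most $1$. We can apply $L$, because one application of $U$ gives $u$ to any required accuracy. For a large constant $C$ set
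\[
k=\lceil C\log N\rceil,\qquad t=6400\,k^3\log n,\qquad\eta=\frac{\delta}{20kn},\qquad\ell^*=\lceil\log_2(n/\delta)\rceil .
\]

Each round builds three partitions $\cP_1,\cP_2,\cP_3$. Call an edge \emph{cut} if all three separate its ends. We use three so that the probability of being cut is quadratic in $d_{ij}$, to match Lemma~\ref{lem:entropy}.

To estimate the cut weight at each vertex, draw vectors $\xi^{p,a}\in\{\pm1\}^n$ for $p\in[3]$ and $a\in[k]$. Each $\xi^{p,a}$ is constant on the parts of $\cP_p$, with independent uniform signs. Let
\begin{equation}\label{eq:c}
c_i=\frac1k\sum_{a=1}^k\sum_{j\ne i}w_{ij}\prod_{p=1}^3\big(1-\xi^{p,a}_i\xi^{p,a}_j\big)
=-\frac1k\sum_{a=1}^k\sum_{X\subseteq[3]}(-1)^{|X|}\,\xi^{X,a}_i\,(L\xi^{X,a})_i ,
\end{equation}
where $\xi^{X,a}=\prod_{p\in X}\xi^{p,a}$. The second equality holds because the product over $p$ vanishes at $j=i$. Thus $c$ can be computed with $8k$ applications of $L$.

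\begin{algorithm}[t]
\caption{\textsc{Learn}$(U,\delta)$}\label{alg:learn}
\begin{algorithmic}[1]
\State $\mu^0\gets\one$, \ $B_0\gets0$
\For{$\ell=0,\dots,\ell^*-1$}
\State Let $D_\ell=\diag(\mu^\ell)$ and $W=(D_\ell+tL)^{-1}D_\ell$
\Repeat
\State For $p\in[3]$, $a\in[k]$, draw $g^{p,a}\in\R^n$ with independent standard Cauchy entries
\State Compute $y^{p,a}$ with $\|y^{p,a}-Wg^{p,a}\|_\infty\le\eta$, using the preconditioner $D_\ell+B_\ell$\label{line:solve}
\State Draw independent uniform shifts $\theta^{p,a}\in[0,1)$
\State For $p\in[3]$, let $\cP_p$ group the vertices $i$ by the tuple $(\lfloor y_i^{p,a}+\theta^{p,a}\rfloor)_{a\in[k]}$
\State Draw the signs in~\eqref{eq:c} and compute $\tilde c$ with $\|\tilde c-c\|_\infty\le2^{-\ell}/32$
\State $\mu^{\ell+1}\gets2\tilde c+2^{-\ell}\one/4$
\Until{$\sum_i\mu^{\ell+1}_i\le n2^{-\ell-1}$}
\State $B_{\ell+1}\gets B_\ell+\sum_{p=1}^3V(\cP_p,\mu^\ell)$
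\EndFor
\State Compute $\tilde u$ with $u\le\tilde u\le2u$
\State \Return $H=2B_{\ell^*}+3\diag(\tilde u)$
\end{algorithmic}
\end{algorithm}

Call one execution of the inner loop a \emph{trial}. For a set $E$ of edges, let $\deg_E(i)$ be the weight of the edges of $E$ at $i$.

\begin{lemma}\label{lem:trial}
Consider a trial in round $\ell$, and suppose $\mu^\ell>0$ and $\sum_i\mu_i^\ell\le n2^{-\ell}$. Let $E$ be the set of cut edges. With high probability,
\begin{enumerate}
\item[(a)] $V(\cP_p,\mu^\ell)\preceq8tL$ for each $p$, and
\item[(b)] $\mu_i^{\ell+1}\ge\deg_E(i)+2^{-\ell}/8$ for each $i$.
\end{enumerate}
Moreover, the trial passes the exit test with probability at least $1/3$.
\end{lemma}

\begin{proof}
Let $X^{p,a}_{ij}=(W_i-W_j)g^{p,a}$. The Cauchy law is $1$-stable, so $X^{p,a}_{ij}$ is distributed as $d_{ij}Z$ for a standard Cauchy variable $Z$. We use $\Pr[|Z|\le2]<3/4$ and $\E|Z|^{2/3}=1/\cos(\pi/3)=2$.

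(a) If $i$ and $j$ share a part of $\cP_p$, then $|X_{ij}^{p,a}|\le1+2\eta\le2$ for all $a$. When $d_{ij}>1$ this has probability at most $(3/4)^k$. Take a union bound over pairs and apply Lemma~\ref{lem:overlap}.

(b) The product in~\eqref{eq:c} is zero for an edge that is not cut. For a cut edge it takes values in $\{0,8\}$ and has mean $1$. By Hoeffding's inequality, with high probability its average over $a$ lies in $[1/2,2]$ for every cut edge. Then $\frac12\deg_E(i)\le c_i\le2\deg_E(i)$, and so
\begin{equation}\label{eq:mu}
\deg_E(i)+\tfrac3{16}2^{-\ell}\ \le\ \mu_i^{\ell+1}\ \le\ 4\deg_E(i)+\tfrac5{16}2^{-\ell}.
\end{equation}

For the last claim, condition on all the vectors $g^{p,a}$ and $y^{p,a}$. The shifts are drawn afterwards, so the shift $\theta^{p,a}$ separates $i$ from $j$ with probability $\min\{1,|y_i^{p,a}-y_j^{p,a}|\}\le|X_{ij}^{p,a}|^{2/3}+2\eta$. The conditional probability that $\{i,j\}$ is cut is therefore at most $\prod_p\sum_a(|X_{ij}^{p,a}|^{2/3}+2\eta)$. This bound depends only on the Cauchy vectors, and its three factors are independent. Hence
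\[
\Pr[\{i,j\}\in E]\le\big(2k(d_{ij}^{2/3}+\eta)\big)^3\le32k^3(d_{ij}^2+\eta^3).
\]
The total edge weight is at most $n/2$, and $2^{-\ell}\ge\delta/n$. By Lemma~\ref{lem:entropy} and the choice of $t$ and $\eta$, the expected weight of $E$ is at most
\[
32k^3\,\frac{\log n}{t}\,n2^{-\ell}+16k^3\eta^3n\le\frac{n2^{-\ell}}{100}.
\]
So with probability at least $1/2$ the weight of $E$ is at most $n2^{-\ell}/50$. If~\eqref{eq:mu} also holds, then $\sum_i\mu_i^{\ell+1}\le(\frac8{50}+\frac5{16})n2^{-\ell}<n2^{-\ell-1}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:learn}]
With high probability every round ends within $O(\log N)$ trials, all trials satisfy Lemma~\ref{lem:trial}(a) and (b), and all Cauchy samples have magnitude $N^{O(1)}$. Assume this. Let $E_0$ be the set of all edges, and let $E_{\ell+1}$ be the set of edges cut in the last trial of round $\ell$. For all $\ell\le\ell^*$ and all $i$,
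\[
\deg_{E_\ell}(i)\le\mu_i^\ell,\qquad 2^{-\ell}/4\le\mu_i^\ell\le n2^{-\ell}.
\]
We claim that
\begin{equation}\label{eq:invariant}
B_\ell\preceq24t\ell\,L\qquad\text{and}\qquad L\preceq2B_\ell+2D_\ell .
\end{equation}
The first inequality follows from Lemma~\ref{lem:trial}(a).

For the second, note that every edge lies in $E_\ell$ or in $E_h\setminus E_{h+1}$ for some $h<\ell$. The edges of $E_\ell$ contribute at most $2x^\top D_\ell x$ to $x^\top Lx$. An edge of $E_h\setminus E_{h+1}$ lies inside a part $C$ of one of the three partitions of round $h$. For any $z$, the edges of $E_h$ inside $C$ contribute at most
\[
\sum_{\{i,j\}\in E_h,\ i,j\in C}2w_{ij}\big((x_i-z)^2+(x_j-z)^2\big)\le2\sum_{i\in C}\mu_i^h(x_i-z)^2 .
\]
Minimizing over $z$ and summing over parts, partitions and rounds proves~\eqref{eq:invariant}.

From~\eqref{eq:invariant} we get
\[
\frac{1}{24\ell+1}(D_\ell+B_\ell)\preceq D_\ell+tL\preceq(2t+1)(D_\ell+B_\ell).
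\]
This uses only the rounds before $\ell$. So Lemmas~\ref{lem:star} and~\ref{lem:iter} implement line~\ref{line:solve} with $\ot(1)$ applications of $L$ and $\ot(n)$ time. The partitions are found by sorting, and the stated cost follows.

Finally, $D_{\ell^*}\preceq\delta I\preceq\diag(u)$. Hence $U\preceq2B_{\ell^*}+3\diag(u)\preceq H\preceq48t\ell^*\,U$, and $t\ell^*=O(\log^5N)$.
\end{proof}

\subsection{Preconditioning RCDD Matrices}

\begin{algorithm}[t]
\caption{\textsc{Precondition}$(S,\delta)$}\label{alg:precon}
\begin{algorithmic}[1]
\State $J\gets\lceil\log_2(2/\delta)\rceil$, \ $M\gets S-\beta_JI$, \ $G_0\gets I$
\For{$j=0,\dots,J-1$}
\State Use the preconditioner $G_j$ to apply $(M+\beta_jI)^{-1}$ and its transpose, and hence $\sym Y_j$\label{line:apply}
\State $H_j\gets\textsc{Learn}(\sym Y_j,\ \delta^2/8)$
\State $G_{j+1}\gets\beta_{j+1}I+H_0+\dots+H_j$
\EndFor
\State \Return $G_J$
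\end{algorithmic}
\end{algorithm}

\begin{proof}[Proof of Theorem~\ref{thm:precon}]
We run Algorithm~\ref{alg:precon}, in the notation of~\eqref{eq:scales}. Since $\beta_J\le\delta/2$ and $\sym S\succeq\delta I$,
\[
\|Mx\|_2^2=\|Sx\|_2^2-2\beta_Jx^\top Sx+\beta_J^2\|x\|_2^2\le\|x\|_2^2 .
\]
So $M$ is $(\delta/2)$-dominant. For $j<J$ we have $\delta/2<\beta_j\le1$, and Lemma~\ref{lem:resolvent}(b) shows that $\sym Y_j$ is $(\delta^2/8)$-dominant.

We show by induction that the singular values of $G_j^{-1/2}(M+\beta_jI)G_j^{-1/2}$ lie in $[\Omega(\log^{-7}N),4]$. For $j=0$ they lie in $[1,2]$. Suppose the claim holds for $j$. Since $Y_j=\beta_jI-\beta_j^2(M+\beta_jI)^{-1}$, Lemmas~\ref{lem:star} and~\ref{lem:iter} implement line~\ref{line:apply} with $\ot(1)$ products and $\ot(n)$ time per application. Theorem~\ref{thm:learn}, with size parameter $8N^2$, then gives $H_j$ using $\ot(1)$ such applications. Summing the guarantees for $H_0,\dots,H_j$ gives
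\[
F_{j+1}\preceq G_{j+1}\preceq O(\log^5N)F_{j+1},
\]
and Lemma~\ref{lem:sym} gives the claim for $j+1$. There are $J=O(\log N)$ rounds, and $M+\beta_JI=S$.
\end{proof}

\subsection{Scaling General M-Matrices}\label{sec:scaling}

The remaining step is the reduction of~\cite{AJSS} from M-matrices to RCDD matrices. We include it to check that it needs only products.

\begin{proof}[Proof of Theorem~\ref{thm:msolve}]
Rescale so that $s=1$. For $\alpha\ge0$ let $Z_\alpha=(M+\alpha I)^{-1}$. The Neumann series gives $I/(1+\alpha)\le Z_\alpha\le M^{-1}$ and $A\le M^{-1}$ entrywise. So $A$ and $Z_\alpha$ have $\ell_1$, $\ell_2$ and $\ell_\infty$ norms at most $K$. Say that $\alpha$ is \emph{ready} if we have stored $\ot(n)$ numbers with which $Z_\alpha$ and $Z_\alpha^\top$ can be applied by one call to Lemma~\ref{lem:iter}, using products with $A$ directly.

\emph{Making a shift ready.} Suppose $\alpha\le2K$ and some routine applies $Z_\alpha$ and $Z_\alpha^\top$. Two calls to it give vectors $r$ and $l$ such that all entries of $(M+\alpha I)r$ and $(M+\alpha I)^\top l$ lie in $[1/2,3/2]$. Since $Z_\alpha\ge0$, all entries of $r$ and $l$ lie in $[1/(6K),3K/2]$. Then
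\begin{equation}\label{eq:scaled}
S=\frac1{9K^3}\diag(l)(M+\alpha I)\diag(r)
\end{equation}
is $1/(108K^4)$-dominant. We store $l$, $r$ and the star form that Theorem~\ref{thm:precon} computes for $S$. This makes $\alpha$ ready.

\emph{Lowering the shift.} Suppose $\alpha$ is ready. Let $\alpha'=\alpha/2$ if $\alpha>1/K$, and $\alpha'=0$ otherwise. The vector $v=M^{-1}\one$ has entries in $[1,K]$, so $(M+\alpha I)v\ge(\alpha+1/K)v$. Hence $(\alpha-\alpha')Z_\alpha v\le v/2$. The map
\[
x\mapsto Z_\alpha\big(b+(\alpha-\alpha')x\big)
\]
is therefore a $\frac12$-contraction in the norm $\max_i|x_i|/v_i$, and its fixed point is $Z_{\alpha'}b$. So $O(\log N)$ inexact iterations apply $Z_{\alpha'}$. The transpose is handled in the same way, and we can then make $\alpha'$ ready.

We start at $\alpha=2K$, where the Neumann series converges with ratio at most $1/2$. After $O(\log K)$ steps the shift $0$ is ready. Applying $Z_0$ to $b$ with accuracy $\epsilon/(K+1)$ gives the required $x$.
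\end{proof}

\section{Finding Top Eigenvalues and Eigenvectors}\label{sec:perron}

In logarithmic coordinates, the Perron problem asks for $z$ and $\lambda$ with $T(z)=z+\lambda\one$, where $T(x)=\log(Ae^x)$. Nonlinear Perron--Frobenius theory~\cite{LN} studies this equation for any map that preserves order and commutes with adding constants. We solve it for the following class.

\begin{definition}[Smooth Map]
Let $\sigma>0$. A map $T:\R^n\to\R^{n'}$ is \emph{$\sigma$-smooth} if for each $x$ there is a row-stochastic matrix $P(x)$ such that, for all $h$,
\begin{equation}\label{eq:smooth}
-\frac1\sigma\log\big(P(x)e^{-\sigma h}\big)\le T(x+h)-T(x)\le\frac1\sigma\log\big(P(x)e^{\sigma h}\big).
\end{equation}
\end{definition}

By~\eqref{eq:smooth}, $P(x)$ is the Jacobian of $T$, and the entries of $T(x+h)-T(x)$ lie between $\min_ih_i$ and $\max_ih_i$. The power mean inequality gives the basic examples. If $A\ge0$ has no zero row and $0<|p|\le\sigma$, then $x\mapsto p^{-1}\log(Ae^{px})$ is $\sigma$-smooth. So is $x\mapsto Px+b$ for stochastic $P$. Substituting one copy of~\eqref{eq:smooth} into another shows that a composition of $\sigma$-smooth maps is $\sigma$-smooth, with no loss in $\sigma$.

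A \emph{query} to $T$ returns $T(x)$ to inverse-polynomial additive error, or applies $P(x)$ or $P(x)^\top$. These are the operations that automatic differentiation provides.

\begin{theorem}[Nonlinear Perron Vectors]\label{thm:nonlinear}
Let $\sigma,R\ge1$, $\epsilon\in(0,1)$ and $N\ge n\sigma R/\epsilon$. Let $T:\R^n\to\R^n$ be $\sigma$-smooth, and suppose $T(z)=z+\lambda^*\one$ for some $z$ with $\osc(z)\le R$. With high probability one can compute $x\in[0,5R]^n$ with $\osc(T(x)-x)\le\epsilon$, using $\ot(\sigma R)$ queries at points of $[0,5R]^n$ and $\ot(n\sigma R)$ additional time. Every entry of $T(x)-x$ is then within $\epsilon$ of $\lambda^*$.
\end{theorem}

\subsection{A Newton Step}

For $\alpha\in(0,1]$ and $\lambda\in\R$, let $\gamma=1/(1+\alpha)$ and $\Phi(x)=\gamma(T(x)-\lambda\one)$. The map $\Phi$ preserves order and is a $\gamma$-contraction in $\ell_\infty$. Let $x^*$ be its fixed point. Iterating $\Phi$ shows that $\Phi(x)\ge x$ implies $x\le x^*$, and that $\Phi(x)\le x$ implies $x\ge x^*$.

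The radius of convergence in the next lemma does not depend on $\alpha$. Its proof is a discrete form of Khas'minskii's argument for exponential moments~\cite{Kha}.

\begin{lemma}\label{lem:newton}
Suppose $f=\Phi(x)-x\ge0$ and $\|x^*-x\|_\infty\le\tau$. Let $P=P(x)$, let $u$ solve
\begin{equation}\label{eq:newton}
\big(\diag(e^{\sigma f})-\gamma P\big)u=(1-\gamma)\one,
\end{equation}
and let $h=-\sigma^{-1}\log u$. Then $h\ge0$, $\Phi(x+h)\ge x+h$, and $0\le x^*-(x+h)\le2\sigma\tau^2\one$.
\end{lemma}

\begin{proof}
Replacing $T(x)$ by $\sigma T(x/\sigma)$, we may assume $\sigma=1$. By~\eqref{eq:smooth} and the concavity of the logarithm, for all $y$,
\[
-\log\big(\gamma Pe^{-y}+(1-\gamma)\one\big)\le\Phi(x+y)-\Phi(x)\le\log\big(\gamma Pe^{y}+(1-\gamma)\one\big).
\]
The matrix in~\eqref{eq:newton} is an M-matrix with row sums at least $1-\gamma$, so $0<u\le\one$ and $h\ge0$. The lower bound with $y=h$ gives $\Phi(x+h)\ge x+f-\log(e^fu)=x+h$. Hence $h\le\Delta$, where $\Delta=x^*-x$.

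Let $v=e^\Delta$. The upper bound with $y=\Delta$ gives $e^{-f}v\le\gamma Pv+(1-\gamma)\one$. Let $\Gamma=(I-\gamma P)^{-1}\ge0$, and note that $(1-\gamma)\Gamma\one=\one$. Rearranging this inequality and~\eqref{eq:newton},
\[
v-\one\le\Gamma\big[(\one-e^{-f})v\big]\le e^{\tau}\Gamma f,\qquad
\one-u=\Gamma\big[(e^f-\one)u\big]\ge e^{-\tau}\Gamma f .
\]
Thus $\Delta\le v-\one\le e^{2\tau}(\one-u)\le e^{2\tau}h$, and $\Delta-h\le(1-e^{-2\tau})\Delta\le2\tau^2\one$.
\end{proof}

\subsection{Perron Problem}

\begin{proof}[Proof of Theorem~\ref{thm:nonlinear}]
Normalize $z$ so that $0\le z\le R\one$. For any $\alpha$ and $\lambda$, let $c=(\lambda^*-\lambda)/\alpha$. The vector $y=z+c\one$ satisfies $\Phi(y)\le y$ and $\Phi(y-R\one)\ge y-R\one$. Hence $\osc(x^*)\le2R$.

Let $\tau_0=1/(8\sigma)$. We proceed in stages with decreasing $\alpha$. Each stage starts from a vector $x$ with
\begin{equation}\label{eq:stage}
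\osc\big(T(x)-(1+\alpha)x\big)\le\alpha\tau_0/2 .
\end{equation}
For $\alpha=1$, such a vector is found by $O(\log(\sigma R)+1)$ iterations of $x\gets T(x)/2$ from $0$, since this map halves $\osc(x-x^*)$. All iterates, here and below, have oscillation at most $5R$. We shift them by constants into $[0,5R]^n$ before querying.

\emph{One stage.} By~\eqref{eq:stage} we can compute $\lambda$ with $0\le T(x)-(1+\alpha)x-\lambda\one\le\alpha\tau_0\one$. Then $\Phi(x)\ge x$ and $\Phi(x+\tau_0\one)\le x+\tau_0\one$. So the hypothesis of Lemma~\ref{lem:newton} holds with $\tau=\tau_0$.

Suppose it holds for some $\tau$ with $\alpha\tau_0/24\le\tau\le\tau_0$. After scaling its rows, \eqref{eq:newton} is a system in $I-\gamma\diag(e^{-\sigma f})P$. The inverse of this matrix has $\ell_\infty$ and $\ell_1$ norms at most $n/(1-\gamma)$, and the entries of $u$ lie in $[e^{-1/8},1]$. So with $\ot(1)$ queries and $\ot(n)$ time, Theorem~\ref{thm:msolve} gives $\tilde h$ with $\|\tilde h-h\|_\infty\le\zeta$, where $\zeta=(1-\gamma)\tau/12$. Put $x'=x+\tilde h-(\tau/6)\one$. Then
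\[
\Phi(x')\ge x+h-\zeta\one-\gamma(\tau/6)\one\ge x'
\qquad\text{and}\qquad
\|x^*-x'\|_\infty\le\tau/4+\zeta+\tau/6\le\tau/2 .
\]
So the hypothesis holds for $x'$ with $\tau/2$. After $O(\log(2/\alpha))$ such steps we have $0\le x^*-x\le(\alpha\tau_0/24)\one$. This implies
\begin{equation}\label{eq:end}
\osc\big(T(x)-(1+\alpha)x\big)\le\alpha\tau_0/8,\qquad\osc(x)\le3R .
\end{equation}

\emph{The next stage.} Let $\alpha'=(1-\tau_0/(24R))\alpha$. By~\eqref{eq:end}, $\osc(T(x)-(1+\alpha')x)\le\alpha\tau_0/4\le\alpha'\tau_0/2$, which is~\eqref{eq:stage} for $\alpha'$.

We stop after the first stage with $\alpha\le\epsilon/(4R)$. There are $O(\sigma R\log(4R/\epsilon))$ stages, and~\eqref{eq:end} gives $\osc(T(x)-x)\le\epsilon$. Finally, $(T(x)-x)_i\le\lambda^*$ at a coordinate that maximizes $x-z$, and the reverse inequality holds at one that minimizes it. This proves the last claim.
\end{proof}

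\begin{proof}[Proof of Theorem~\ref{thm:perron}]
Apply Theorem~\ref{thm:nonlinear} to $T(x)=\log(Ae^x)$ with $\sigma=1$, $R=1+\log K$ and accuracy $\epsilon/2$. The Jacobian is $P(x)=\diag(Ae^x)^{-1}A\diag(e^x)$. Comparing $\one$ with the Perron vector shows that the row sums of $A$ lie in $[\rho(A)/K,\,K\rho(A)]$. So for $x\in[0,5R]^n$, all entries of $Ae^x$ are within a factor $(nK)^{O(1)}$ of $\|A\|_2$, and a query costs $O(1)$ products. We return $r=e^x$, and choose $s$ so that $\log s$ is within $\epsilon/2$ of $(T(x)-x)_1$.
\end{proof}

The bound $K$ need not be known in Theorem~\ref{thm:perron}. Try $K=2,4,16,256,\dots$ with accuracy $\epsilon/2$, and halt each attempt when its budget is spent. Accept only if one further product, with its error bound, certifies the stated inequalities. The error bound is computable because $\|A\|_2\le\|A\one\|_2\le\sqrt n\|A\|_2$.

\section{Applications}\label{sec:apps}

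\subsection{Markov Chains}

\begin{corollary}
Let $P$ be a stochastic matrix with stationary distribution $\pi$ and total variation mixing time at most $t_{\rm mix}$. With high probability, $\pi$ can be computed to $\ell_1$ error $\epsilon$ using $\log^{O(1)}(nt_{\rm mix}/\epsilon)$ products and $n\log^{O(1)}(nt_{\rm mix}/\epsilon)$ additional time.
\end{corollary}

\begin{proof}
Let $1-\gamma=\epsilon/(8t_{\rm mix})$ and $p=(1-\gamma)(I-\gamma P^\top)^{-1}\one/n$. The law of the chain after $k$ steps is within $2\cdot2^{-\lfloor k/t_{\rm mix}\rfloor}$ of $\pi$ in $\ell_1$. Hence $\|p-\pi\|_1\le4(1-\gamma)t_{\rm mix}=\epsilon/2$. Compute $p$ by Theorem~\ref{thm:msolve} with $K=n/(1-\gamma)$.
\end{proof}

Suppose a directed graph arrives as a stream of edge insertions and deletions. One pass gives the degrees, and each further pass computes a product. So polylogarithmically many passes and $\ot(n)$ words of memory suffice. For comparison, the random walk method of~\cite{DGP} uses about $\sqrt{t_{\rm mix}}$ passes.

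\subsection{Convolutions and Graph Kernels}

Let $A$ be a sum of polylogarithmically many matrices $D_1CD_2$, where $D_1,D_2$ are non-negative diagonal matrices and $C$ is a non-negative Toeplitz or multilevel Toeplitz matrix with a fixed number of levels. Such matrices describe nonlocal diffusion with variable coefficients on subsets of a grid. They can have $n^2$ nonzero entries, but the fast Fourier transform applies them in $\ot(n)$ time. Theorems~\ref{thm:perron} and~\ref{thm:msolve} then run in $\ot(n)$ time, with no smoothness, decay or symmetry assumption on $C$.

Next consider two $n$-vertex graphs with $d$ edge labels, and let $A_l$ and $B_l$ be their adjacency matrices for label $l$. Their random walk kernel~\cite{VSKB} is $q^\top(I-\lambda W)^{-1}p$ with $W=\sum_lA_l\otimes B_l$. The algorithm of~\cite{AJSS} takes time nearly linear in $\nnz(W)$, which can be of order $n^4$. A product with $W$ is the map $X\mapsto\sum_lA_lXB_l^\top$. So Theorem~\ref{thm:msolve} computes the kernel in $\ot(dn^{\omega+o(1)})$ time, where $\omega$ is the exponent of matrix multiplication.

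\subsection{Inverse M-Matrices}

\begin{corollary}\label{cor:inverse}
Let $M=I-A$ and $K$ be as in Theorem~\ref{thm:msolve}. With high probability, $M$ can be applied to accuracy $\epsilon$ using $\ot(1)$ products with $M^{-1}$ and $M^{-\top}$, and $\ot(n)$ additional time.
\end{corollary}

\begin{proof}
Two products give the scaling~\eqref{eq:scaled} with $\alpha=0$. So it suffices to apply a $\delta$-dominant matrix $S$, with $\delta=1/(108K^4)$, given routines for $S^{-1}$ and $S^{-\top}$. Let
\[
Y_\beta=\beta S(S+\beta I)^{-1}=(S^{-1}+\beta^{-1}I)^{-1}.
\]
For $\beta=\delta/2$ we have $\|\beta S^{-1}\|_2\le1/2$, so a Neumann series applies $Y_\beta$ and its transpose.

Given such routines, a second Neumann series applies $Y_{2\beta}=Y_\beta(I-Y_\beta/(2\beta))^{-1}$ and its transpose, because $\|Y_\beta\|_2\le\beta$. By Lemma~\ref{lem:resolvent}(b) and Theorem~\ref{thm:precon} we can compute a star form $G$ that preconditions $Y_{2\beta}$. Then $G^{-1}$ preconditions $S^{-1}+(2\beta)^{-1}I$. So Lemmas~\ref{lem:star} and~\ref{lem:iter} give new routines for $Y_{2\beta}$ and its transpose that call only $S^{-1}$, $S^{-\top}$ and $G$.

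Since $\|S-Y_\beta\|_2=\|S^2(S+\beta I)^{-1}\|_2\le1/\beta$, it suffices to double $\beta$ a total of $O(\log(K/\epsilon))$ times.
\end{proof}

In particular, a linear system in an explicitly given inverse M-matrix, such as a Leontief inverse or the Green's function of a Markov chain, can be solved in $\ot(n^2)$ time. The symmetric case is due to~\cite{JSS,JLMSST}.

\subsection{Tensors and Matrix Scaling}

A Perron vector of a non-negative tensor $a$ of order $d+1$ is a positive solution of
\[
\sum_{j_1,\dots,j_d}a_{ij_1\dots j_d}\,r_{j_1}\cdots r_{j_d}=\rho\,r_i^d\qquad(i\in[n])
\]
with $\rho>0$. The map $T_i(x)=d^{-1}\log\sum a_{ij_1\dots j_d}e^{x_{j_1}+\dots+x_{j_d}}$ is an averaging map followed by a power mean of exponent $d$, so it is $d$-smooth. If the tensor has $m$ nonzero entries, a query takes $O(dm)$ operations, counting exponentials and logarithms. If it has a Perron vector with entry ratio at most $K$, Theorem~\ref{thm:nonlinear} solves the equations to relative error $\epsilon$ in $d^2m\log^{O(1)}(dnK/\epsilon)$ operations.

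Finally, suppose a non-negative matrix $A$ can be scaled to have positive row sums $p$ and column sums $q$, using column factors with ratio at most $e^R$, where $R\ge1$. The Sinkhorn map
\[
T(x)=\log q-\log\big(A^\top(p/Ae^x)\big)
\]
is $1$-smooth and has a fixed point of oscillation at most $R$. Scaling the columns by $e^x$ and the rows by $p/Ae^x$ gives row sums $p$ and column sums $qe^{x-T(x)}$. So Theorem~\ref{thm:nonlinear} attains relative error $\epsilon$ in every marginal with $R\log^{O(1)}(nR/\epsilon)$ exact products. This extends the $\ot(R\cdot\nnz(A))$ bound of~\cite{CMTV} to implicit matrices.

\appendix
\section{Proofs for Section~\ref{sec:prelim}}\label{app}

\begin{proof}[Proof of Lemma~\ref{lem:star}]
The $i$th entry of $V(\cP,\mu)x$ is $\mu_i(x_i-\bar x_C)$, where $\bar x_C$ is the $\mu$-weighted mean of $x$ on the part $C$ containing $i$. So $G$ can be applied in time linear in its size.

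For the inverse, keep the variable $z$ of each part instead of minimizing over it. This gives a positive definite SDD matrix $\hat G$ with $\ot(n)$ nonzero entries and $x^\top Gx=\min_z\|(x,z)\|_{\hat G}^2$. Thus $G$ is a Schur complement of $\hat G$, and $G^{-1}b$ is the first block of $\hat G^{-1}(b,0)$. The first block $x$ of the vector returned by Theorem~\ref{thm:sdd} satisfies $\|x-G^{-1}b\|_G\le\eta\|G^{-1}b\|_G$. Since $G$ is moderate, passing to $\ell_2$ norms loses a factor $N^{O(1)}$.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:iter}]
To solve $Bx=y$, start from $x=0$ and repeat
\[
x\gets x+b^{-2}G^{-1}B^\top G^{-1}(y-Bx).
\]
Let $C=G^{-1/2}BG^{-1/2}$, $\kappa=b/a$ and $e=G^{1/2}(x-B^{-1}y)$. An exact step multiplies $e$ by $I-C^\top C/b^2$, which has norm at most $1-\kappa^{-2}$. The matrices $B$, $G$ and their inverses have norm $N^{O(1)}$. So applications of accuracy $\eta$ add an error of norm at most $\eta N^{O(1)}(\|e\|_2+\|y\|_2)$. For a small enough inverse-polynomial $\eta$, each step gives
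\[
\|e_{\rm new}\|_2\le\big(1-\tfrac12\kappa^{-2}\big)\|e\|_2+\eta N^{O(1)}\|y\|_2 .
\]
Hence $O(\kappa^2\log N)$ steps reach any prescribed inverse-polynomial accuracy. The matrix $B^\top$ satisfies the same hypothesis.
\end{proof}

\begin{proof}[Proof of Lemma~\ref{lem:resolvent}]
(a) Let $v=Qx$, so that $x=v+Mv/\beta$ and $Yx=Mv$. Then $\|v\|_2^2\le v^\top x$, which gives $\|Q\|_2\le1$. Also
\[
x^\top Yx=v^\top Mv+\|Mv\|_2^2/\beta\ge\|Yx\|_2^2/\beta,
\]
which in turn gives $\|Y\|_2\le\beta$. The same argument applied to $M^\top$ gives the bound for $Y^\top$.

(b) We have $Q\ge0$, so $Y=\beta(I-Q)$ has non-positive off-diagonal entries. Also $\|Y\|_2\le\|M\|_2\|Q\|_2\le1$. Each row sum of $M$ is at most its diagonal entry, which is at most $1$. So $(M+\beta I)\one\le(1+\beta)\one$, and $Q\one\ge\frac{\beta}{1+\beta}\one$. Therefore $Y\one=QM\one\ge\frac{\delta\beta}{1+\beta}\one$. The column sums are bounded in the same way.
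\end{proof}

\end{document}
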